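\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\SFH}{\mathit{SFH}}
\newcommand{\EH}{\mathit{EH}}
\newcommand{\HF}{\widehat{\mathit{HF}}}
\newcommand{\wt}{\widetilde}
\newcommand{\dfn}[1]{{\em #1}}

\begin{document}

\title{Tight Contact Structures on Long Dehn Fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct tight contact structures on Dehn fillings of hyperbolic 3-manifolds with any number of cusps. Under a generic condition on the homology of the cusps, every filling that avoids finitely many slopes on each cusp is tight for at least one orientation. Without the condition, exceptions can accumulate only at rational slopes along which the cusps split homologically.
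\end{abstract}

\maketitle

\section{Introduction}

Which closed 3-manifolds carry a tight contact structure? When Etnyre studied the question on lens spaces \cite{Et}, Stein fillings and taut foliations were the only general sources of examples. Much has been settled since. An irreducible manifold has a tight structure if its first Betti number is positive \cite{Ga,ET} or if it is toroidal \cite{Co,HKM1}. The Poincar\'e sphere has none for one of its orientations \cite{EH}, and Lisca and Stipsicz found all Seifert manifolds with this defect \cite{LS}. What remains are the hyperbolic rational homology spheres. For them the question is open even if we are free to choose the orientation.

Lens spaces are the Dehn fillings of $T^2\times I$. In this paper we replace $T^2\times I$ by a cusped hyperbolic manifold. By J\o rgensen and Thurston \cite{Th1}, the closed hyperbolic manifolds of volume at most $v$ are Dehn fillings of finitely many cusped ones. Thus a contact version of the hyperbolic Dehn surgery theorem would settle the existence question for all but finitely many manifolds of each bounded volume. We prove such a theorem away from one homological degeneracy.

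Throughout, $X$ is a compact oriented 3-manifold with boundary tori $T_1,\dots,T_p$, $p\ge1$, whose interior is hyperbolic of finite volume. We call a closed manifold \dfn{tight} if it has a tight contact structure, positive or negative. The \dfn{support} of a class in $H_2(X,\partial X;\R)$ is the set of tori on which its boundary is non-zero. We say $X$ is \dfn{divisible} if its boundary tori can be partitioned into two non-empty sets, each of which is the support of a class. In Section~\ref{main} we show:

\medskip\noindent{\bf Theorem \ref{surgery}.} {\em If $X$ is not divisible, there is a finite set of slopes on each $T_i$ such that every Dehn filling of $X$ avoiding these slopes is tight.}\medskip

The hypothesis holds for links with generic linking numbers and any number of components. It also holds for the magic manifold and the minimally twisted 5-chain link (Corollary~\ref{links}).

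The theorem follows from a statement about arbitrary $X$. A sequence of multislopes $\psi^n=(\psi^n_1,\dots,\psi^n_p)$ is \dfn{long} if, for each $i$, the slopes $\psi^n_i$ are pairwise distinct. A multislope $\sigma$ is \dfn{split} if $X$ is divisible by two classes whose boundaries are parallel to $\sigma$.

\medskip\noindent{\bf Theorem \ref{limit}.} {\em Suppose a long sequence $\psi^n$ converges to $\sigma\in(\R P^1)^p$ and no $X(\psi^n)$ is tight. Then $\sigma$ is rational and split.}\medskip

This leaves a single way for the bounded volume statement to fail.

\medskip\noindent{\bf Corollary \ref{volume}.} {\em Any infinite set of non-tight closed hyperbolic manifolds of bounded volume contains a long sequence of fillings of one divisible $X$, whose slopes converge to a split rational multislope.}\medskip

We do not settle the split case, and we do not control which orientation is tight.

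Earlier general results on fillings mostly go through foliations. Li and Roberts found taut foliations on all small surgeries on a non-trivial knot in $S^3$ \cite{LR}. The closest work is that of Massoni and Zung \cite{MZ}, who describe the multislopes realized by foliations and contact structures transverse to a given flow. They also show that planar surfaces obstruct such foliations. Foliations cannot prove our theorems, since long fillings are often L-spaces. In another direction, Colin and Honda proved tightness for open books with enough fractional twisting \cite{CH2}, and tight structures have been classified on many surgeries on the figure-eight knot and the Whitehead link \cite{CM,MN}.

The main difficulty comes from having several cusps, whose slopes may approach their limits from different sides and at unrelated rates. We use two tests for tightness, and a count of eigenvalues shows that one of them applies.

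The first test doubles a knot exterior. If the contact invariants of a positive and a negative filling both vanish, then the double behaves as if it had Giroux torsion. This argument was suggested by the immersed curves of Hanselman, Rasmussen and Watson \cite{HRW}, though it does not use them.

The second test is the heart of the paper. It starts from the Eliashberg--Thurston filling of $Y\times I$ \cite{ET}, which needs a positive and a negative contact structure. We build the positive one on $Y$, but the negative one {\em only on the universal cover}. The Stokes obstruction to the negative structure is sent to infinity along a free subgroup of $\pi_1(Y)$, in the manner of the Ponzi schemes of Block and Weinberger \cite{BW}. The structures proved tight in this way are universally tight.

\section{Contact Structures and Their Invariants}\label{basic}

Here we fix conventions and list the facts we quote. Contact structures are co-oriented. Near a boundary torus we use coordinates $(x,y)\in\R^2/\Z^2$ and an outward coordinate $r$, with $dx\wedge dr\wedge dy>0$. Slope means $dy/dx$. Then $\ker(dy-u\,dx)$ is a positive contact structure if $\partial_ru>0$ and a negative one if $\partial_ru<0$. A \dfn{linear layer} is a piece $T^2\times[\theta_1,\theta_2]$ of $\ker(\cos\theta\,dy-\sin\theta\,dx)$. Cutting a linear collar along a torus of rational slope $\psi$ and collapsing the leaves gives a contact structure on the Dehn filling along $\psi$.

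We use sutured Floer homology over $\Z/2$. A contact manifold with convex boundary has a class $\EH\in\SFH(-Z,-\Gamma)$ \cite{HKM2}. For a closed manifold, with a ball removed, this is the Ozsv\'ath--Szab\'o class $c(\xi)$.

\smallskip
(F1) $\EH$ vanishes for overtwisted structures, and for structures containing a linear layer of angle $2\pi$ \cite{HKM2,GHV}. If a closed contact manifold has a weak filling whose symplectic form is exact on the boundary, then it has a strong filling \cite{El2}, and so $c(\xi)\ne0$ \cite{Gh}.

\smallskip
(F2) A contact layer attached to the boundary induces a gluing map. These maps are functorial and preserve $\EH$. Gluing two sutured manifolds along a torus induces a bilinear pairing that preserves $\EH$ \cite[Theorems 1.1 and 1.3]{HKM3}. (We project away the extra factor $\HF(S^1\times S^2)$, sending its contact class to $1$.) The gluing map of a layer is the pairing with the class of that layer. All these maps commute with the maps induced by surgery in the interior \cite{Ju2}.

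\smallskip
Let $Z$ have one boundary torus. For a primitive vector $a$ with a chosen angle $\angle a\in\R$, let $H(a)=\SFH(-Z,-\Gamma_a)$, where $\Gamma_a$ consists of two sutures parallel to $a$. If $\angle a<\angle b$, the linear layer between these angles, perturbed to have convex boundary, gives a map $f\colon H(a)\to H(b)$. If also $\det(a,b)=1$ and $\angle b-\angle a<\pi$, this layer is a basic slice. The basic slice of the other sign then gives a map $\bar f\colon H(a)\to H(b)$.

\smallskip
(F3) In the last situation, $H(a)\xrightarrow{f}H(b)\xrightarrow{\bar f}H(b-a)$ is exact. This is part of the bypass triangle \cite{EVZ}. Two consecutive basic slices of opposite signs form an overtwisted layer if their outer slopes are adjacent in the Farey graph and their total angle is less than $\pi$ \cite{Ho}.

\smallskip
(F4) Let $\det(b,\psi)=1$. Surgery on a curve of slope $\psi$ pushed into $Z$ gives an exact sequence
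\[
H(b-\psi)\xrightarrow{\ \Phi\ }H(b)\xrightarrow{\ G\ }\HF(-Z(\psi)),
\]
which is part of the surgery triangle \cite[Theorem 4.18]{LY}. The last group is that of the connected sum of $Z(\psi)$ with a solid torus having two longitudinal sutures. The map $G$ is induced by contact $(+1)$-surgery, and takes $\EH$ to the class of the filling by the tight solid torus (compare \cite{BS}). Both basic slices from $b-\psi$ to $b$ act by isomorphisms on the last group. So by (F2), for $z\in H(b-\psi)$, the classes $Gz$, $Gfz$ and $G\bar fz$ vanish together.

\smallskip
(F5) Let $F\subset Z$ be an oriented surface with $\chi(F)<0$ and coherently oriented essential boundary, and put $h(a)=\partial F\cdot a$. For $z\in H(a)$ in a single spin$^c$ structure, let $e(z)$ be half the value of its relative Chern class on $F$. Call $e(z)-h(a)/2$ the \dfn{tail} of $z$ and $e(z)+h(a)/2$ its \dfn{head}. With the right sign for $e$, the Euler classes of basic slices \cite{Ho} show that $f$ preserves the tail and $\bar f$ preserves the head. By the adjunction inequality \cite{Ju1}, if $z\ne0$ then the interval between its tail and head meets $[\chi(F)/2,-\chi(F)/2]$.

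\section{Contact Structures Along a Taut Surface}\label{forms}

In this section $N$ is an irreducible link exterior in a rational homology sphere. A \dfn{spanning surface} $F\subset N$ is connected, incompressible and norm-minimizing, has $\chi(F)<0$, and meets every boundary torus in coherently oriented essential curves. Cutting along $F$ gives a taut sutured manifold $N_F$.

\subsection{Making contact forms}

A \dfn{product region} is a submanifold $P=A\times[-1,1]$ of $N_F$, possibly empty, with $A\times\{\pm1\}\subset R_\pm$. We require that $P\cap\partial N$ be a union of fibers and that {\em every component of $P$ meet $\partial N$}.

Remove $P$ from $N$, together with collars of $F$ and $\partial N$, and call the rest $\mathcal G$. It is obtained from $N_F$ by decomposing along product disks and annuli and discarding products. So it is a taut sutured manifold \cite[Lemma 3.12]{Ga}. The removed set is fibered by intervals. Let $V$ be a vector field along these fibers, tangent to $\partial N$ and positively transverse to $F$.

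Choose a smooth map $\varphi\colon N\to\R/\Z$ that is $0$ on $\mathcal G$, has $V\varphi>0$ off $\mathcal G$, and has $\varphi^{-1}(1/2)=F$. Put $\omega=d\varphi$. The non-zero levels of $\varphi$ are copies of $F$. The zero level, off $\mathcal G$, is a copy of the base of the union of $P$ with the collar of $\partial N$. Hence every leaf of $\ker\omega$ in $N\setminus\mathcal G$ reaches $\partial N$.

The following is a two-sided relative of the construction in \cite{CH1}.

\begin{prop}\label{beta}
There are 1-forms $\beta_\pm$ and a closed 2-form $\Omega$ on $N$, exact on $\partial N$, such that
\begin{enumerate}
\item near $\mathcal G$ we have $\pm\beta_\pm\wedge d\beta_\pm>0$ and $\beta_\pm\wedge\Omega>0$;
\item off $\mathcal G$ we have $\pm\omega\wedge d\beta_\pm>0$ and $\omega\wedge\Omega>0$.
\end{enumerate}
Consequently, for large $K$, the form $K\omega+\beta_+$ is a positive contact form, $K\omega+\beta_-$ is a negative one, and $\Omega$ is positive on both kernels.
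\end{prop}

\begin{proof}
Let $\mathcal G_0$ be $\mathcal G$ with a collar of its boundary removed. No component of $R_\pm(\mathcal G_0)$ is closed. By \cite[Theorems 3.13 and 4.2]{Ga}, $\mathcal G_0$ has a $C^\infty$ co-oriented foliation $\cF=\ker\alpha_0$ with the following properties. It is tangent to $R_\pm$ and transverse to the sutures, where it has no Reeb annuli. Every interior leaf meets a closed transversal or a transverse arc from $R_-$ to $R_+$. Extend $V$ transversely to $\cF$, with $\alpha_0(V)=1$.

No leaf of $\cF$ is a closed surface. Such a leaf would separate $N$, with the connected surface $F$ on one side, and no transversal of the above kinds could cross it.

{\em The form $\Omega$.} Consider closed curves that are positively transverse to $\cF$ in $\mathcal G_0$, positively transverse to $\ker\omega$ in a thin neighborhood of $F$, and directed by $V$ elsewhere. There is such a curve through every point. Indeed, a transversal entering $\mathcal G_0$ can run close to $R_-$ as far as a suture and then cross to $R_+$. A flow line of $V$ leaving $\mathcal G_0$ reaches $F$, and the same holds in backward time. Near $F$ we can move to any point, since $F$ is connected.

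Cover $N$ by finitely many tubes of such curves, enlarging $N$ slightly to cover its boundary. Let $\Omega$ be the sum of their Thom forms. Then $\Omega$ is positive on $\cF$ and on $\ker\omega$. Outside $\mathcal G_0$ and away from $F$, its kernel is spanned by $V$. It is exact on $\partial N$, because closed curves have zero intersection with boundary-parallel tori.

{\em Strips.} We spread positivity along leaves as in \cite[Chapter 2]{ET}. Take oriented coordinates $(s,y,z)$ along an arc in a leaf, with $s$ running along the arc and $\alpha_0=g\,dz$. Let $b(y,z)\ge0$ be a bump function, and let $m(s)$ increase from $0$. The \dfn{strip form} $\eta=g\,m\,b\,dy$ satisfies
\[
\langle\eta\rangle:=\alpha_0\wedge d\eta+\eta\wedge d\alpha_0=g^2m'b\,ds\wedge dy\wedge dz\ge0.
\]
If the arc ends on a suture, $\eta$ need not be cut off at its end.

If a leaf misses the sutures, then its closure contains an exceptional minimal set. That set has a loop with non-trivial linear holonomy \cite{Sa}. By \cite[\S2.6]{ET} there is then a 1-form supported near the loop with $\langle\cdot\rangle\ge0$, and with strict inequality along the loop. A large multiple of this form absorbs the cut-off of any strip that ends close to the loop.

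By compactness, a finite sum $\eta$ of these forms has $\langle\eta\rangle>0$ on $\mathcal G_0$. We choose the strips along $R_\pm$ with $m'/m$ large and keep the other summands off $R_\pm$. Then $d\eta>0$ on $R_\pm$ as well. Adding a multiple of $\alpha_0$, we may assume $\eta(V)=0$. For small $\epsilon$ the forms $\beta_\pm=\alpha_0\pm\epsilon\eta$ satisfy (1) on $\mathcal G_0$.

{\em The collar.} Near a suture use coordinates $(s,y,t)$ with $V=\partial_t$ and with $\partial_s$ outward and tangent to $\cF$. Let the strips arrive along $\partial_s$. Then $\beta_\pm=dt+u_\pm dy$ with $\pm\partial_su_\pm>0$. Extend $u_\pm$ outward, keeping this inequality, until it depends only on $s$.

Near $R_\pm$ each of our two forms is $dt+b_t$, with $db_t$ an area form of the appropriate sign. Extend it slightly, and then replace $t$ in $b_t$ by a function of $t$ whose derivative drops quickly from $1$ to $0$. The contact condition is affine in this derivative and holds at both of its extreme values, so it is preserved.

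We now have contact forms near $\mathcal G$ that are positive on $V$ and whose Reeb field near $\partial\mathcal G$ is $V$. So (1) holds, and (2) holds near $\mathcal G$. Extend $\beta_\pm$ arbitrarily to $N$. Then add large multiples of finitely many strip forms for $\ker\omega$ that end on $\partial N$ and avoid $\mathcal G$. This gives (2) everywhere.

The last assertion follows from $(K\omega+\beta)\wedge d\beta=K\omega\wedge d\beta+\beta\wedge d\beta$ and the similar formula with $\Omega$ in place of $d\beta$.
\end{proof}

\subsection{Filling the boundary}

Let $\xi_+$ and $\xi_-$ be a positive and a negative contact structure on $N$. Let $\Omega$ be a closed 2-form that is positive on both and exact on $\partial N$. Call this triple \dfn{admissible} if each boundary torus $T_i$ has coordinates in which $\partial_y$ is positively transverse to both structures. The two characteristic foliations on $T_i$ then have rotation numbers $s_i^\pm\in\R$, which we call their slopes.

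The triple from Proposition~\ref{beta} is admissible. Its slopes tend to those of $\partial F$ as $K\to\infty$.

\begin{lem}\label{fill}
Let $(\xi_+,\xi_-,\Omega)$ be admissible.
\begin{enumerate}
\item Suppose $\psi$ is rational and $s_i^+<\psi_i<s_i^-$ for all $i$. Then $\xi_\pm$ extend to $N(\psi)$, and $N(\psi)\times[-1,1]$ is a weak filling of $(N(\psi),\xi_+)\sqcup(-N(\psi),\xi_-)$.
\item Suppose $\psi',\psi''$ are rational and $s_i^+<\psi'_i\le\psi''_i<s_i^-$ for all $i\ne k$. Let $Z_1$ be $N$ filled along these $\psi'_i$, and let $Z_2$ be $-N$ filled along these $\psi''_i$. Then there is a weakly fillable contact manifold $M=Z_1\cup L\cup Z_2$ in which $L$ is a linear layer. The interior of $L$ may be taken to contain all finite slopes above any given number greater than $s_k^+$, in increasing order. If $N$ has only one boundary torus, the symplectic form is exact.
\end{enumerate}
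\end{lem}

\begin{proof}
Attach collars to $N$ and extend $\xi_\pm$ slightly. Let $y(x)$ be the leaf of a characteristic foliation through $(x_0,y_0)$. Replace the coordinate $y_0$ by $\ell^{-1}\int_0^\ell y(x_0+s)\,ds$, with $\ell$ large. In the new coordinates the foliation has pointwise slope close to its rotation number.

Thus, after isotopies in the collar that move only $y$, we can continue $\xi_\pm$ as $\ker(dy-u^\pm dx)$. We can make $u^\pm$ a function of $r$ alone at the cost of an arbitrarily small change in slope. Beyond that point $u^+$ may be any increasing function and $u^-$ any decreasing one.

The form $dx\wedge dr$ is positive on all these planes. Cut off a primitive of $\Omega$ in the collar and add $g(r)\,dx\wedge dr$, with $g$ growing rapidly from $0$. This extends $\Omega$ so that it stays positive on $\xi_\pm$ and, after rescaling $r$, equals $dx\wedge dr$ for $r\ge1$.

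Choose a 1-form $\vartheta$ with $\vartheta\wedge\Omega>0$ that equals $dy$ for $r\ge1$. For small $\epsilon$, the form
\[
\varpi=\Omega+\epsilon\,d(s\vartheta),\qquad s\in[-1,1],
\]
is symplectic, and is positive on $\xi_\pm$ along $s=\pm1$. For $r\ge1$ it is toric, with moment coordinates $(v_1,v_2)=(-r,\epsilon s)$.

In the collar of a torus that is to be filled, make symplectic cuts down to the region
\[
v_1+\psi'_iv_2\ge-3,\qquad v_1+\psi''_iv_2\ge-3.
\]
Since $\psi_i'\le\psi_i''$, the first line bounds this region where $v_2>0$, and the second where $v_2<0$. If the lines differ, resolve their corner by further cuts. Choose $u^+$ and $u^-$ to reach $\psi'_i$ and $\psi''_i$ exactly where the lines meet $s=1$ and $s=-1$. The contact structures then descend to the fillings and are still dominated by $\varpi$. This proves (1).

For (2), take $u^\pm=\pm r/\epsilon$ for $r\ge2$ in the collar of $T_k$. There $\xi_\pm$ is the kernel of the Liouville form $v_1dx+v_2dy$. Close off this end of the strip with a convex arc. Over the arc the Liouville form continues the linear layer. Finally, if $N$ has one boundary torus, then $H^2(N;\R)=0$, so $\varpi$ is exact.
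\end{proof}

\section{Two Tests for Tightness}

\subsection{Doubling}

\begin{lem}\label{born}
Let $Z$ be a contact manifold with one boundary torus and a linear collar ending at the rational slope $\psi$. Let $\EH_\psi\in H(\psi)$ be its class, after making the boundary convex. Suppose that the contact filling $Z(\psi)$ is a rational homology sphere whose contact class vanishes.
\begin{enumerate}
\item $\EH_\psi$ lies in the image of $f\colon H(a)\to H(\psi)$ for vectors $a$ with $\angle\psi-\angle a$ arbitrarily close to $\pi$.
\item If $Z$ contains a surface $F$ as in {\rm(F5)} with $|\partial F\cdot\psi|>-\chi(F)$, this also holds for some $a$ with $\angle\psi-\angle a>\pi$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $b$ with $\det(b,\psi)=1$ and with angle so close to $\angle\psi$ that it occurs in the collar. Put $b_j=b-j\psi$, so that $\angle b_j$ decreases to $\angle\psi-\pi$.

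We first show that $\Phi\colon H(b_{j+1})\to H(b_j)$ is a linear combination of $f$ and $\bar f$. The surgery takes place in an invariant collar. So by (F2), $\Phi$ is the pairing with a class $\kappa$ in the homology of $T^2\times I$ with sutures $b_{j+1}$ and $b_j$. This sutured manifold is the Hopf link exterior with meridional sutures. Its homology has rank one in each of four spin$^c$ structures, with Chern classes dual to $\pm(b_j-b_{j+1})$ and $\pm(b_j+b_{j+1})$. An annulus of slope $\psi$ misses the surgery curve, so the Chern classes occurring in $\kappa$ vanish on it. This leaves the first two summands, which are generated by the classes of the basic slices.

We now find homogeneous classes $z_j\in H(b_j)$ with $Gz_j=0$ and $fz_j=\EH_\psi$. We may assume $\EH_\psi\ne0$. Start with $z_0=\EH_b$, the class of the part of $Z$ inside the torus of slope $b$. Given $z_j$, (F4) gives $z_j=\Phi z$ for some $z$. By (F3), the composite
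\[
H(b_{j+1})\xrightarrow{\bar f}H(b_j)\xrightarrow{f}H(\psi)
\]
is zero. So $f$ must occur in $\Phi$. If $\Phi=f$, let $z_{j+1}$ be the appropriate homogeneous part of $z$.

Suppose $\Phi=f+\bar f$. The spin$^c$ shifts of $f$ and $\bar f$ differ by $[\psi]$, which has infinite order in $H_1(Z)$. Index the relevant homogeneous parts $z^{(i)}$ of $z$, $i\in\Z$, so that
\[
fz^{(0)}+\bar fz^{(1)}=z_j,\qquad fz^{(i)}=\bar fz^{(i+1)}\quad(i\ne0).
\]
By (F4), $Gz^{(i)}$ and $Gz^{(i+1)}$ vanish together for $i\neq0$. Since $z^{(i)}=0$ for $i\ll0$, we get $Gz^{(0)}=0$. Put $z_{j+1}=z^{(0)}$. It maps to $\EH_\psi$ because the term $\bar fz^{(1)}$ dies in $H(\psi)$. This proves (1).

For (2), orient $F$ so that $h(\psi)>0$, and choose $b$ so that $h(b)>0$. All the $z_j$ have the same tail $d$, and $d\le-\chi(F)/2$ because $z_0\ne0$. Hence $d-h(\psi)<\chi(F)/2$.

Take $j$ with $h(b_{j-1})\le0$. The class $\bar fz_j\in H(b_{j-1})$ has head $d+h(b_j)\le d-h(\psi)$ and tail $d-h(\psi)$. So it vanishes by (F5). By (F3), $z_j=fz'$ for a homogeneous $z'\in H(-\psi)$, again with tail $d$. The class $\bar fz'\in H(b)$ has head $d-h(\psi)$ and tail $d-h(\psi)-h(b)$, so it vanishes too. By (F3), $z'$ comes from $H(-b-\psi)$, and the angle of $-b-\psi$ is less than $\angle\psi-\pi$.
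\end{proof}

\begin{prop}\label{double}
Let $M=Z_1\cup L\cup Z_2$ be a closed contact manifold with non-zero contact class, where $L$ is a linear layer. Let $\psi',\psi''$ be rational slopes in the interior of $L$ for which $Z_1(\psi')$ and $Z_2(\psi'')$ are rational homology spheres. Suppose that either
\begin{enumerate}
\item $\angle\psi'<\angle\psi''$, or
\item $\psi'=\psi''$, and $Z_1$ contains a surface $F$ as in {\rm(F5)} with $|\partial F\cdot\psi'|>-\chi(F)$.
\end{enumerate}
Then $Z_1(\psi')$ or $Z_2(\psi'')$ has non-zero contact class, and so is tight.
\end{prop}

\begin{proof}
Suppose both classes vanish. Apply Lemma~\ref{born} to the part of $M$ before the torus of slope $\psi'$, and to the part after the torus of slope $\psi''$. By (F2), the class of $M$ is then obtained by pairing a class on $Z_1$ and a class on $Z_2$ with the class of a linear layer. In either case we can make the angle of this layer greater than $2\pi$. By (F1) the class of $M$ vanishes, a contradiction.
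\end{proof}

\subsection{Short loops}\label{short}

For the rest of this section we make the following assumptions.

\smallskip
$(*)$ The long sequence $\psi^n$ converges to a finite multislope $\sigma$, and each $Y_n=X(\psi^n)$ is a hyperbolic rational homology sphere. The set $J\subset\{1,\dots,p\}$ is non-empty, and $N_n$ is obtained by filling each $T_i$, $i\notin J$, along $\psi^n_i$. There is a spanning surface $F_n\subset N_n$ whose slopes $t^n_i$, $i\in J$, satisfy
\[
t^n_i\to\sigma_i,\qquad t^n_i<\psi^n_i,\qquad\text{and}\qquad\psi^n_i<\sigma_i\ \text{ if $\sigma_i$ is rational}.
\]

Isotope $F_n$ to meet the filled cores minimally. Then $F_n^\circ=F_n\cap X$ is essential in $X$. By $(*)$, the lengths of all its boundary curves tend to infinity.

Cut $X$ into truncated convex ideal polyhedra \cite{EP}, and put $F_n^\circ$ in normal form \cite{FP}. There are finitely many types of normal disk. Each has a non-negative combinatorial area, which is zero only for vertex links and boundary bigons \cite[\S2]{FG}. We measure distance in $F_n^\circ$ in the graph dual to the normal disks. Constants $c,C$ are independent of $n$.

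\begin{lem}\label{genus}
There is an $R$ such that, for large $n$, every normal disk of $F_n^\circ$ is the base point of two loops of length at most $R$ with non-zero intersection number.
\end{lem}

\begin{proof}
Let $A_\rho$ be the surface formed by the disks within distance $\rho$ of a given disk, and let $|A_\rho|$ be their number. As in Plante's theorem \cite{Pl}, $|A_\rho|$ grows polynomially. To see this, number the disks of each type consecutively. Crossing a normal arc changes the number by $j\mapsto\pm j+k$, where the sign and $k$ depend only on the types of the arc and the two disks. After $\rho$ steps the number is determined by a sign and boundedly many integers of size at most $\rho$. So $|A_\rho|\le C\rho^C$ for $\rho\geq 1$.

Next, a connected union of disks of area zero has bounded size. No disk of another type lies between such a disk and the face or edge that it encircles. So neighboring disks of area zero have the same position in their stacks, and each type occurs at most once in the union.

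Suppose $A_\rho$ is planar, and let $\phi$ be the number of arcs in its frontier. For fixed $\rho$ and large $n$, $A_\rho$ contains no whole boundary curve of $F_n^\circ$. So each of its boundary circles contains a frontier arc, and $\chi(A_\rho)\ge-\phi$. By Gauss--Bonnet its area is at most $C\phi$. By the previous paragraph,
\[
|A_\rho|\le C\phi\le C'(|A_{\rho+1}|-|A_\rho|).
\]
Thus $|A_\rho|$ grows exponentially for as long as $A_\rho$ is planar. It must therefore have positive genus for some bounded $\rho$. Its fundamental group is generated by loops of length at most $2\rho+1$, and two of these have non-zero intersection number.
\end{proof}

Pass to a subsequence in which the same disk types occur. Then all the $F_n^\circ$ lie in a fibered neighborhood of one branched surface $B$, transverse to the fibers.

Fix $i\in J$. Let $\gamma$ be a simple closed curve of infinite slope on $T_i$ that crosses this neighborhood along fibers, away from the edges. Let $w_n=|\partial F_n\cdot\gamma|$, so that $w_n\to\infty$.

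\begin{lem}\label{stack}
There is a $c>0$ such that, for large $n$, some fiber in $\gamma$ contains a segment $I$ crossing $\lfloor cw_n\rfloor+1$ sheets of $F_n$, with the following properties.
\begin{enumerate}
\item These sheets remain adjacent and parallel along all paths of length at most $R$.
\item They have the same co-orientation.
\item $I$ lies in a simple closed curve homologous to $\gamma$ that meets $\partial F_n$ in exactly $w_n$ points.
\end{enumerate}
\end{lem}

\begin{proof}
The normal disks cut the polyhedra into regions. All but boundedly many of these lie between two parallel disks. Hence only boundedly many regions are within distance $R$ of an exceptional one. It follows that $\gamma\cap\partial F_n$ falls into boundedly many runs of consecutive points, each of which satisfies (1).

Suppose two adjacent sheets in a run had opposite co-orientations. The arc between them then has both ends in $R_+$, say. Since $\partial F_n$ is coherently oriented, this arc is homotopic into $R_+$. Take loops $a,b$ from Lemma~\ref{genus} on one sheet, and their parallel copies $a',b'$ on the other. Since $R_+$ is incompressible, $a'$ and $b'$ are freely homotopic in $R_+$ to $a$ and $b$. So $a'\cdot b'=a\cdot b$. But the parallelism reverses orientation, so $a'\cdot b'=-a\cdot b$. This contradiction shows that every run satisfies (2).

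In the universal cover of $T_i$, the lifts of $\partial F_n$ are lines $L_j$, $j\in\Z$, which we orient toward increasing $x$. Let $q_j$ be the last point of $L_j$ on a fixed lift of $\gamma$. Two runs that both cross $L_j$ and $L_{j+1}$ do so in the same order. So $q_j$ and $q_{j+1}$ lie in the same run unless some run begins or ends there. This happens boundedly often as $j$ ranges over one period, which has length $w_n$. Hence at least $\lfloor cw_n\rfloor+1$ consecutive $q_j$ lie in one run. Let $I$ be the segment through them.

Along each $L_j$, the last crossings with the translates of the lift of $\gamma$ occur in the order of those translates. So we can join each $q_j$ to $q_{j+1}$ across the strip between $L_j$ and $L_{j+1}$ by arcs that are equivariant and disjoint, using the arcs of $I$ where they are given. This proves (3).
\end{proof}

\subsection{Passing to the universal cover}

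\begin{prop}\label{cover}
Under the assumptions $(*)$, infinitely many $Y_n$ carry a universally tight positive contact structure.
\end{prop}

\begin{proof}
{\em Step 1: boxes.} Fix $i\in J$, take the stack of Lemma~\ref{stack}, and put $\ell=\lfloor cw_n\rfloor$. In its first sheet take two loops from Lemma~\ref{genus}, joined to $I$ by a short arc, which we call the \dfn{stem}. Let $A$ be an immersed ribbon neighborhood of this graph. It meets $\partial X$ only at the end of the stem. After passing to a subsequence, $A$ and its immersion in $B$ do not depend on $n$. Do this for each $i\in J$.

The regions between consecutive sheets over these ribbons form, after a slight thickening, a product region $P\subset (N_n)_{F_n}$. Each component of $P$ meets $\partial N_n$, because of the stems. Apply Section~\ref{forms} to this $P$, with $V$ running along the fibers over $B$ in the stacks. We obtain $\omega,\beta_\pm,\Omega$, which depend on $n$ in an uncontrolled way.

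For each $i\in J$ we also obtain an immersed box $A\times[0,\ell]\to N_n\setminus\mathcal G$. It covers the fixed map $A\to B$, and pulls $\omega$ back to $dz$. Its multiplicity is bounded independently of $n$.

The two loops do not commute in $\pi_1X$. So there are words $u,v$ in them that generate a Schottky group. The holonomies of $Y_n$ converge on $\pi_1X$ to the holonomy of $X$ \cite{Th1}, and being Schottky is an open condition. Hence $u$ and $v$ generate a free subgroup of rank two in $\pi_1Y_n$ for all large $n$.

\smallskip
{\em Step 2: a flow to infinity.} Let $\wt N$ be the preimage of $N_n$ in the universal cover $\wt Y$ of $Y_n$. Let $\hat A\times[0,\ell]$ be a component of the pullback of a box to $\wt N$. The lifts of $u$ and $v$ to $\hat A$ form a family of 4-valent trees, whose vertices are the lifts of the base point. Orient each tree away from one of its ends. Each vertex then has one incoming edge and three outgoing edges.

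Define a 1-current on $\hat A$ as follows. On each edge, its multiplicity grows linearly from $1$ to $2$. On each lifted stem, extended slightly past $\partial X$ and oriented inward, its multiplicity grows from $1/2$ to $1$. At each vertex the inflow is $2+1$ and the outflow is $3$. So within $\hat A$ the boundary of this current is a density of one sign along the edges and stems, and this density is bounded away from zero.

Average the current over a fixed smooth family of small isotopies of the ribbon. With the right sign, its Poincar\'e dual becomes a smooth 1-form $\nu$ on $\hat A$ satisfying
\begin{equation}\label{nu}
d\nu\le0,\qquad|\nu|\le C|d\nu|,\qquad|\nu|+|d\nu|\le C.
\end{equation}
Here $A$ is oriented as $F_n$ is. The constants depend only on $A$, $u$ and $v$. The form $\nu$ vanishes near the sides of the ribbon, and near $\partial X$ it is pulled back from $A$.

On $T_i$, change the signs of both $x$ and $y$ if necessary, so that $\partial_y$ co-orients $F_n$ positively. The leaves are then oriented by $dx\wedge dr$. Since $d\nu\le0$ and the multiplicity grows inward, $\nu$ restricts to $T_i$ as $-b(x)\,dx$, where $b\ge0$ has fixed positive integral.

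Fix a non-zero bump function $e\ge0$ supported in $(0,1)$, and a small $\delta>0$. On each lifted box put the form $\delta\,\ell\,e(z/\ell)\,\nu$. Let $\eta$ be the sum on $\wt N$ of all these forms, over all $i\in J$.

Locally $\omega=dz$, and $\eta$ is a $z$-dependent 1-form on a disk of $B$. Write $-D$ for its exterior derivative along $B$. The number of summands at a point is bounded, and they all satisfy \eqref{nu}. Therefore
\[
D\ge0,\qquad|\eta|\le CD,\qquad|\partial_z\eta|\le C\delta.
\]
The term $\eta\wedge\partial_z\eta$ thus has size at most $C^2\delta D$. We fix $\delta$, {\em independently of $n$}, so small that
\begin{equation}\label{conf}
(\omega+\eta)\wedge d\eta\le-\tfrac12D
\end{equation}
relative to the volume form $dz\wedge\mathrm{area}$. Since $e'^2\le Ce$, we also have $|\partial_z\eta|^2\le C_nD$, where $C_n$ may depend on $n$.

\smallskip
{\em Step 3: the boundary slopes.} Near $\partial\wt N$ the form $\eta$ is pulled back from $N_n$. By Lemma~\ref{stack}(3), $T_i$ has coordinates in which $\omega=w_n(dy-t^n_i\,dx)$ and the fibers of the box are vertical. In these coordinates the foliation $\ker(\omega+\eta)$ of $T_i$ has return map $R_{t^n_i}\circ h_n$. Here $R_t$ is translation by $t$, and $h_n$ is the flow for a fixed time of the field
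\[
\delta\,(\ell/w_n)\,e(w_ny/\ell)\,\partial_y,
\]
extended periodically. Since $\ell/w_n\to c$, the maps $h_n$ converge to a fixed map $h$ with $h\ge\mathrm{id}$ and $h\ne\mathrm{id}$.

We claim that the rotation number of $R_{t^n_i}h_n$ exceeds $\psi^n_i$ for large $n$. Suppose first that $\sigma_i$ is rational, with denominator $q$. Then $(R_{\sigma_i}h)^q$ moves some point by more than $q\sigma_i$. The same is true of all nearby maps. So for large $n$ the rotation number is at least $\sigma_i$, which is greater than $\psi^n_i$.

Suppose next that $\sigma_i$ is irrational. Every orbit of $R_{\sigma_i}$ then enters the set where $h>\mathrm{id}$, so $R_{\sigma_i}h$ has rotation number greater than $\sigma_i$. The claim follows by continuity.

\smallskip
{\em Step 4: the contact structures.} Now fix a large $n$, and define on $\wt N$
\[
\alpha_+=K\omega+\beta_+,\qquad\alpha_-=K(\omega+\eta)+\beta_-,\qquad\wt\Omega=\Omega-K_0\,d\eta.
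\]
The form $\alpha_+$ is pulled back from $N_n$. Off the support of $\eta$, Proposition~\ref{beta} applies unchanged. The support of $\eta$ projects into a compact subset of $N_n\setminus\mathcal G$.

On that support, \eqref{conf} and $|\eta|\le CD$ show that, for large $K_0$, both $\omega\wedge\wt\Omega$ and $(\omega+\eta)\wedge\wt\Omega$ are at least $\omega\wedge\Omega$. So for large $K$, $\wt\Omega$ is uniformly positive on both $\ker\alpha_\pm$. On the same set, for some $c_n>0$,
\[
\alpha_-\wedge d\alpha_-\le-\tfrac12K^2D-c_nK+C_nK(D+\sqrt D)+C_n.
\]
Since $C_nK\sqrt D\le\frac14K^2D+C_n^2$, this is uniformly negative for large $K$. Thus $\alpha_-$ is a negative contact form.

As $K\to\infty$, the slopes of $\ker\alpha_+$ tend to $t^n_i$, and those of $\ker\alpha_-$ tend to the rotation numbers of Step 3. So we may assume that $s_i^+<\psi^n_i<s_i^-$ for all $i\in J$.

\smallskip
{\em Step 5: tightness.} All our forms are uniformly bounded, and near $\partial\wt N$ they are pulled back from $N_n$. So we can carry out the proof of Lemma~\ref{fill}(1) on $\wt N$, making the extensions over the collars downstairs. We get a symplectic form $\varpi$ on $\wt Y\times[-1,1]$ for which both boundary components are weakly convex. The contact structure on $\wt Y\times\{1\}$ is the lift of a positive contact structure $\xi$ on $Y_n$. In a metric lifted from $Y_n\times[-1,1]$, the form $\varpi$ is bounded, uniformly non-degenerate, and uniformly positive on both contact structures.

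The Gromov--Eliashberg argument \cite{El1} now applies, just as for covers of taut foliations in \cite[\S3.2]{ET}. Choose a uniformly tamed almost complex structure that preserves the two contact structures. If the lift of $\xi$ had an overtwisted disk, the holomorphic disks in its Bishop family would have bounded area. By monotonicity they would stay in a compact set. No spheres can bubble off, since $\wt Y$ is contractible. The usual compactness argument then gives a contradiction. So $\xi$ is universally tight.
\end{proof}

\section{Contact Structures on Dehn Fillings}\label{main}

\subsection{The existence of tight contact structures}

\begin{thm}\label{limit}
Suppose a long sequence $\psi^n$ of multislopes on $X$ converges to $\sigma$, and no $X(\psi^n)$ is tight. Then $\sigma$ is rational and split.
\end{thm}

\begin{proof}
We pass to subsequences freely. We may assume that $Y_n=X(\psi^n)$ and all the partial fillings are hyperbolic \cite{Th1}. By \cite{Ga,ET}, each $Y_n$ is a rational homology sphere. So the boundary map embeds $H_2(X,\partial X;\R)$ as a Lagrangian subspace of $H_1(\partial X;\R)$.

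Choose integral coordinates $(x_i,y_i)$ on each $T_i$ so that $\sigma$ is finite and this Lagrangian is a graph $y=Ax$. The matrix $A$ is rational and symmetric. We identify a class with its vector $x\in\R^p$, and put
\[
Q(t)=\operatorname{diag}(t_1,\dots,t_p)-A.
\]
Then $\ker Q(t)$ consists of the classes with boundary parallel to $t$. In particular $Q(\psi^n)$ is invertible. Let $W=\ker Q(\sigma)$, and let $\nu_+$ and $\nu_-$ be the numbers of positive and negative eigenvalues of $Q(\sigma)$.

Let $I_+$ and $I_-$ be the sets of $i$ with $\sigma_i$ rational and with $\psi^n_i>\sigma_i$ or $\psi^n_i<\sigma_i$, respectively. We may assume these sets do not depend on $n$. Let $W_\pm$ be the subspace of $W$ supported in $I_\pm$. For rational $\epsilon>0$ consider the two boxes
\begin{align*}
\mathcal B_n^-&=\{t:\ t_i=\psi^n_i\text{ on }I_+,\quad\psi^n_i-\epsilon\le t_i\le\psi^n_i\text{ elsewhere}\},\\
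\mathcal B_n^+&=\{t:\ t_i=\psi^n_i\text{ on }I_-,\quad\psi^n_i\le t_i\le\psi^n_i+\epsilon\text{ elsewhere}\}.
\end{align*}
Reversing the orientation of $X$ exchanges their roles.

\medskip
{\em Step 1: for some $\epsilon$ and all large $n$, $Q$ is invertible on both boxes.}

Suppose not. After reversing orientation if necessary, we find $t^n\to\sigma$ with $Q(t^n)$ singular, $t^n\le\psi^n$, and $t_i^n=\psi_i^n$ on $I_+$. The determinant is affine in each variable, so it vanishes somewhere on an edge of the box, and we can take $t^n$ rational.

Reset coordinates of $t^n$ to those of $\psi^n$ for as long as $Q$ can be kept singular. Let $J$ be the set of $i$ for which $t^n_i<\psi^n_i$ still holds. It is non-empty, and we may assume it does not depend on $n$. Every non-zero vector of $\ker Q(t^n)$ is non-zero at each $i\in J$.

Such a vector gives a class in the manifold $N_n$ obtained by filling the tori outside $J$. Represent an integral multiple by a norm-minimizing surface with coherently oriented boundary, and take a component with boundary. Its class also lies in $\ker Q(t^n)$. So it meets every $T_i$, $i\in J$, and is a spanning surface. Thus $(*)$ holds, and Proposition~\ref{cover} gives a contradiction.

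\medskip
{\em Step 2: $W=W_+\oplus W_-$.}

By Step 1, $Q$ has constant signature on $\mathcal B_n^-\cup\mathcal B_n^+$. The lowest corner of $\mathcal B^-_n$ gives a matrix tending to $Q(\sigma)-\epsilon\Pi$, where $\Pi$ projects to the coordinates outside $I_+$. This limit is negative definite on the sum of the negative eigenspaces of $Q(\sigma)$ and a complement of $W_+$ in $W$. So $Q(\psi^n)$ has at least $\nu_-+\dim W-\dim W_+$ negative eigenvalues.

In the same way it has at least $\nu_++\dim W-\dim W_-$ positive eigenvalues. Since $p=\nu_++\nu_-+\dim W$, we get $\dim W\le\dim W_++\dim W_-$.

\medskip
{\em Step 3: every torus lies in the support of some vector of $W$.}

Suppose that $T_k$ does not. Let $x^n$ solve $Q(\psi^n)x^n=e_k$, where $e_k$ is the $k$th basis vector. We claim that $x^n$ is bounded. Otherwise $x^n/|x^n|$ subconverges to a non-zero vector $w_++w_-$ of $W$. Say $w=w_+$ is non-zero; the other case is the same. Then
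\[
0=\langle e_k,w\rangle=\langle Q(\psi^n)x^n,w\rangle=\sum_i(\psi^n_i-\sigma_i)\,x^n_iw_i.
\]
For large $n$ every term with $w_i\ne0$ is positive, which is absurd.

So the classes $x^n$ have bounded Thurston norm. Their boundaries are parallel to $\psi^n_i$ on $T_i$ for $i\neq k$. On $T_k$, the intersection number of the boundary with $\psi^n_k$ is, up to sign, the denominator of $\psi^n_k$. This tends to infinity.

Let $N$ be obtained by filling all tori except $T_k$. Capping off surfaces does not increase the norm. So for large $n$ a spanning surface $F\subset N$ satisfies $|\partial F\cdot\psi^n_k|>-\chi(F)$. Change coordinates on $T_k$ so that $\psi^n_k$ is finite and greater than the finite slope of $\partial F$.

Apply Proposition~\ref{beta} with $P=\emptyset$, and then Lemma~\ref{fill}(2). We get a contact manifold $N\cup L\cup-N$ with $\psi^n_k$ in the interior of $L$. Its contact class is non-zero by (F1). By Proposition~\ref{double}(2), $Y_n$ is tight, a contradiction.

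\medskip
{\em Step 4: $\sigma$ is split.}

Steps 2 and 3 show that $\sigma$ is rational. Suppose it is not split. Then $W$ is not a direct sum of two subspaces with complementary non-empty supports. In particular one of $W_\pm$ is zero. After reversing orientation we may assume that every $\psi^n_i$ decreases strictly to $\sigma_i$.

If $p=1$, a spanning surface has slope $\sigma$. Proposition~\ref{beta}, Lemma~\ref{fill}(2) and (F1) give $X\cup L\cup-X$ with non-zero class, where $L$ contains two slopes $\psi^n<\psi^{n'}$. This contradicts Proposition~\ref{double}(1).

So let $p\ge2$. We will build a similar double from two different fillings.

\smallskip
{\em The classes.} Since $W$ is indecomposable, any two indices lie in a common minimal support of $W$ \cite{Wh}. Given weights $d_1,\dots,d_{p-1}>0$, let $w$ minimize $\sum_{i<p}d_iw_i^2$ among the vectors of $W$ with $w_p=1$. Each $w_i$ is a rational function of the weights.

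This function is not identically zero. To see this, take a minimal support containing $i$ and $p$, and give weight $0$ to its members and weight $1$ to the other indices. The minimization problem is still non-degenerate, and its solution is the vector with that support. So we can choose positive rational weights for which every $w_i$ is non-zero.

The vector $a$ with $a_i=d_iw_i$ for $i<p$, and $a_p=-\sum_{i<p}d_iw_i^2$, is orthogonal to $W$. So $a=-Q(\sigma)x'$ for some rational class $x'$. The class $\ell w+x'$ has slopes
\[
t_i=\sigma_i+a_i/(\ell w_i+x'_i).
\]
For large $\ell$ these are close to $\sigma_i$, and $t_i>\sigma_i$ for $i<p$.

We may rescale $w$ and $x'$ by positive numbers and add multiples of $w$ to $x'$. In this way we arrange that they form a basis for the integral classes in their span, that each $x_i'$ has the sign of $w_i$, and that the Thurston norm is linear on the cone they generate \cite{Th2}.

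If $t'-\sigma$ is small and has positive entries, then $Q(t')$ is invertible. A vector in $\ker Q(t)$ with last entry zero would lie in the kernel of such a matrix. Hence $\ker Q(t)$ is a line.

\smallskip
{\em The surface.} Represent $w$ and $x'$ by norm-minimizing surfaces $S$ and $S'$. Choose them with straight, coherently oriented boundary, with no closed components, and meeting only in essential curves and arcs. Cut $X$ along $S$ and insert $S\times[0,\ell]$. Form the oriented sum of $S'$ with $\ell$ levels of this product.

No disks or spheres appear and Euler characteristics add, so the sum is norm-minimizing. Discard its closed components. The rest is a surface $F$ in the primitive class $\ell w+x'$. Its components are positive multiples of one class, because $\ker Q(t)$ is a line and the boundary is coherently oriented. So $F$ is connected, and is a spanning surface. We take $V=\pm\partial_y$ on $\partial X$.

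Away from the ends of the product, $F$ is the set where $z+g\in\frac12+\Z$, for a fixed map $g\colon S\to\R/\Z$. Cover $S$ by finitely many rectangles, each ending on $\partial S$. On them choose forms $m(s)b(y)\,dy$ as in the proof of Proposition~\ref{beta}, whose exterior derivatives sum to an area form.

Let $S_0$ be the middle level of the product. For large $\ell$, the part of $S_0$ over each rectangle lies well inside a stack of parallel sheets of $F$ over that rectangle. The regions between these sheets form a product region $P$. Apply Proposition~\ref{beta} to $F$ and $P$.

On each stack, multiply $m\,b\,dy$ by a compactly supported non-negative function of a real lift of $\varphi$, equal to $1$ near $S_0$. Let $\lambda$ be the sum of the resulting forms. Then $\lambda$ vanishes near $\mathcal G$, it satisfies $\omega\wedge d\lambda\ge0$, and $d\lambda$ is positive on the levels near $S_0$. Add a large multiple of $\lambda$ to $\beta_+$, and a large multiple of $d\lambda$ to $\Omega$. Now $d\beta_+$ and $\Omega$ are positive on these levels too.

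Let $\omega_S$ be a Thom form for $S_0$, supported on these levels. For every $j>0$, the form $\omega+j\omega_S$ satisfies the inequalities of Proposition~\ref{beta} that involve $\beta_+$ and $\Omega$. So for large $K$, depending on $j$,
\[
\xi_+=\ker\bigl(K(\omega+j\omega_S)+\beta_+\bigr),\qquad\xi_-=\ker(K\omega+\beta_-)
\]
and $\Omega$ form an admissible triple. By taking $j$ and then $K$ large, we can make $s^+$ as close to $\sigma$, and $s^-$ as close to $t$, as we like.

\smallskip
{\em The double.} Let $\mu_n$ be the rational longitude of $X(\psi^n_1,\dots,\psi^n_{p-1})$. It is the value of $t_p$ that makes $Q(\psi_1^n,\dots,\psi^n_{p-1},t_p)$ singular.

At $t_p=\sigma_p$ and for large $n$, this matrix is invertible with $\nu_-$ negative eigenvalues, because $e_p\notin W$. At $t_p=\sigma_p-\epsilon$, for any fixed $\epsilon>0$ and large $n$, it has more than $\nu_-$, because $w_p\neq0$. Hence $\mu_n<\sigma_p$ and $\mu_n\to\sigma_p$. So we can choose $n>n'$ with $\mu_n\ne\mu_{n'}$ and $\psi^{n'}_i<t_i$ for all $i<p$. We then choose $j$ and $K$ so that
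\[
s_i^+<\psi^n_i<\psi^{n'}_i<s^-_i\quad(i<p),\qquad s_p^+<\psi^n_p<\psi^{n'}_p.
\]

Lemma~\ref{fill}(2), with $\psi'=\psi^n$ and $\psi''=\psi^{n'}$, gives a weakly fillable $M=Z_1\cup L\cup Z_2$. It is a rational homology sphere, since $\mu_n\ne\mu_{n'}$. So its contact class is non-zero by (F1). By Proposition~\ref{double}(1), either $Z_1(\psi^n_p)=Y_n$ or $Z_2(\psi^{n'}_p)=-Y_{n'}$ is tight. This contradiction completes the proof.
\end{proof}

\subsection{Finiteness results}

\begin{thm}\label{surgery}
If $X$ is not divisible, there is a finite set of slopes on each $T_i$ such that every Dehn filling of $X$ avoiding these slopes is tight.
\end{thm}

\begin{proof}
Otherwise we can choose, one term at a time, a long sequence of fillings that are not tight. A subsequence converges in $(\R P^1)^p$. By Theorem~\ref{limit} its limit is split, so $X$ is divisible.
\end{proof}

\begin{cor}\label{links}
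Let $X$ be the exterior of a hyperbolic link with $p$ components in an integer homology sphere. Suppose that for each set $I$ of at most $p/2$ components, the matrix of linking numbers between $I$ and the remaining components has rank $|I|$. Then all surgeries avoiding finitely many slopes on each component are tight.
\end{cor}

\begin{proof}
A class supported in $I$ is a combination of Seifert surfaces for the components of $I$, and its total linking number with each other component is zero. So if $|I|\le p/2$ the class is zero. One part of any partition has at most $p/2$ members, so $X$ is not divisible.
\end{proof}

The hypothesis holds for generic linking numbers. For $p=2$ or $3$ it says only that each component links some other component, and this includes the magic manifold. It also holds for the minimally twisted 5-chain link. There, for any set of one or two components, each member has a neighbor outside the set that links no other member.

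\begin{cor}\label{volume}
Any infinite set of non-tight closed hyperbolic 3-manifolds of bounded volume contains a long sequence of fillings of one divisible $X$, whose slopes converge to a split rational multislope.
\end{cor}

\begin{proof}
By the J\o rgensen--Thurston theorem \cite{Th1}, any infinite set of closed orientable hyperbolic manifolds of bounded volume contains a long sequence of fillings of one cusped manifold. Pass to a convergent subsequence and apply Theorem~\ref{limit}.
\end{proof}

\begin{rem}
The split case needs a further idea. Let $\Sigma$ be the Poincar\'e sphere. Then $\Sigma\#-\Sigma$ is not tight \cite{EH}. Take two Seifert-framed parallel copies of a hyperbolic knot in it. Surgery with coefficients $1/n$ and $-1/n$ returns $\Sigma\#-\Sigma$ for every $n$, and these slopes converge to a split multislope. The link exterior contains an essential annulus, so this is not a counterexample to the bounded volume statement. It shows that any treatment of split limits must use the absence of such annuli, and cannot rest on homology and irreducibility alone.
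\end{rem}

\end{document}
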